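\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Splitting of vortex filaments for 3d Euler]{Splitting of thin vortex rings and the motion of nearly parallel helical filaments in the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A thin vortex tube in an ideal fluid is expected to follow the binormal flow, and several nearly parallel tubes to follow the system of Klein, Majda and Damodaran. We study whether these laws hold for the Cauchy problem. The binormal law does not: every nonnegative core profile has arbitrarily small smooth perturbations for which, along a sequence of vanishing core sizes, the vortex ring splits into three rings, none of which moves with the predicted speed. The solutions are smooth and global, and the data are well prepared in the sense of Jerrard and Seis. The perturbed profile changes sign. For helical flows we prove that the Klein--Majda--Damodaran law holds, up to the first collision, for all concentrated data whose cores each have one sign, and that it fails without this condition.
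\end{abstract}
\maketitle

\section{Introduction}

The vorticity $\vec\omega$ of an ideal incompressible fluid filling the whole space is governed by the Euler equations
\begin{equation}\label{euler}
\vec\omega_t+(\mathbf u\cdot\nabla)\vec\omega=(\vec\omega\cdot\nabla)\mathbf u,\qquad
\mathbf u=\operatorname{curl}(-\Delta)^{-1}\vec\omega\qquad\text{in }\R^3\times(0,\infty).
\end{equation}
We are interested in solutions whose vorticity occupies tubes of small radius $\ve$ around curves. Throughout the paper we write
\[
L=|\log\ve|,\qquad \tau=Lt .
\]
A formal computation going back to Da Rios \cite{darios}, see also \cite[Chapter 7]{MB}, predicts that a tube of circulation $4\pi\kappa$ follows the binormal flow
\begin{equation}\label{bin}
\Gamma_\tau=\kappa\,\Gamma_s\times\Gamma_{ss},
\end{equation}
where $s$ is arclength.

\medskip
The \emph{vortex filament conjecture} appears in the literature in two forms. The existence form asks for some family of solutions of \eqref{euler} that follows a given solution of \eqref{bin}. For circles and helices such families were built in \cite{fraenkel,ddmw}. The Cauchy form asserts that vorticity which is concentrated around a curve at $t=0$ stays close to the solution of \eqref{bin} on an interval $0\le\tau\le\tau_0$ independent of $\ve$; see for instance the introductions of \cite{GM,GZ2}. This is the form needed to use \eqref{bin} for prediction.

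For vorticity of one sign, the Cauchy form has been proved for rings \cite{BCM0,GJZ} and for helices \cite{DLM,GZ2}. Jerrard and Seis \cite[Theorem 2]{JS} require neither a sign nor a symmetry. They take \emph{well prepared} data: the vorticity is within $O(\ve)$ of a closed curve in the flat norm, and the energy exceeds the least value compatible with this by $O(1)$. They obtain \eqref{bin} under the additional hypothesis that at every later time the vorticity is still within $O(\ve)$ of some sufficiently regular curve of the same length. Whether concentration persists is the first question raised in \cite{JS}, and it is left open there.

\medskip
Our first result is that concentration need not persist, and that the Cauchy form of the conjecture is false for well prepared data. We identify $\R^2$ with $\C$, write $x=(x',x_3)$ and $r=|x'|$, and denote by $\mathbf e_\phi$ the azimuthal unit vector. Given a profile $W\in C_c^\infty(\R^2)$ with $\int W=4\pi$ and an angle $\theta$, consider the ring
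\begin{equation}\label{ring}
\vec\omega(x,0)=\frac1{\ve^2}\,W\Big(e^{-i\theta}\,\frac{x_3+i(r-1)}{\ve}\Big)\,\mathbf e_\phi .
\end{equation}
The solution is axisymmetric without swirl, hence smooth and global \cite[Section 4.3]{MB}. These data are well prepared for every $W$: the flat norm bound follows from Stokes' theorem, and the energy is $8\pi^2L+O(1)$ by \eqref{ringG} below. The law \eqref{bin} predicts that the vorticity stays near the circle $\{r=1,\ x_3=\tau\}$.

For $0<\nu\le1$ we set
\[
(k_1,k_2,k_3)=\frac{(1+\nu,\ \nu+\nu^2,\ -\nu)}{1+\nu+\nu^2},\qquad\text{so that}\qquad \sum_j k_j=\sum_j k_j^2=1,
\]
and we consider profiles of the form
\begin{equation}\label{profile}
W=\sum_{j=1}^3k_j\,W_0(\,\cdot-p_j),\qquad p_1=0,\qquad 0\le W_0\in C_c^\infty(\R^2),\quad \int W_0=4\pi .
\end{equation}
Whatever the points $p_2,p_3$, the difference $W-W_0$ is $O(\nu)$ in every Sobolev norm.

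\begin{theorem}\label{teo1}
There is $\nu_0>0$ with the following property. Let $0<\nu<\nu_0$ and let $W_0$ be any function as in \eqref{profile}. Then there exist points $p_2,p_3$ and numbers $\tau_0,C>0$, independent of $\ve$, and for every small $\ve$ an angle $\theta_\ve$, such that the solution of \eqref{euler} with data \eqref{ring}--\eqref{profile} and $\theta=\theta_\ve$ is a sum of three rings $\vec\omega_j$ of circulations $4\pi k_j$ satisfying
\[
\supp\vec\omega_j\Big(\cdot,\frac\tau L\Big)\subset\Big\{|x_3-k_j\tau|+|r-1|\le C\,\frac{\log L}{L}\Big\},\qquad 0\le\tau\le\tau_0 .
\]
One can take $\theta_\ve=0$ along a sequence $\ve\to0$.
\end{theorem}

We have $k_3<0<k_2<k_1<1$. Thus for each fixed $\tau\in(0,\tau_0]$ the limit consists of three distinct circles, one of which has moved backwards, and a fixed neighborhood of the predicted circle contains no vorticity at all. In particular, the hypothesis at positive times cannot be removed from \cite{JS}, and the sign condition cannot be removed from \cite{BCM0}.

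Theorem \ref{teo1} has no bearing on the existence form of the conjecture. It also relies on the small negative part of $W$. We do not decide the Cauchy form for non-symmetric data whose vorticity is everywhere aligned with the oriented curve.

\medskip
For $N$ nearly parallel filaments $x'=L^{-1/2}X_j(x_3,\tau)$ with circulations $4\pi\kappa_j$ and core constants $\alpha_j$, Klein, Majda and Damodaran \cite{KMD} formally derived the system
\begin{equation}\label{KMD}
\pp_\tau X_j=i\alpha_j\kappa_j\,\pp_s^2X_j+2i\sum_{k\ne j}\kappa_k\frac{X_j-X_k}{|X_j-X_k|^2}.
\end{equation}
It was obtained from the Gross--Pitaevskii equation in \cite{JSm}. For the Euler equations, Guerra and Musso \cite{GM} constructed rigidly rotating solutions corresponding to a regular polygon of helices, with or without a central filament. Further co-rotating configurations were treated by Cao and Wan \cite{CW}. These flows have the form
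\begin{equation}\label{hel}
\vec\omega(x,t)=w\big(e^{-ix_3/h}x',t\big)\,\big(ix'/h,\,1\big),\qquad h\ne0 .
\end{equation}
The Cauchy problem is globally well posed in this class when $w(\cdot,0)$ is bounded and compactly supported \cite{GZ1}.

Our second result covers every helical solution of \eqref{KMD}, rigid or not, and all concentrated data with cores of one sign.

\begin{theorem}\label{teo2}
Let $h\neq0$, $\kappa_j\neq0$, $\alpha_j>0$ and $M\ge1$ be given. Let $X_j=e^{is/h}z_j(\tau)$ solve \eqref{KMD} without collisions on $[0,T]$. Let $w(\cdot,0)=\sum_{j=1}^Nw_j$, where each $w_j$ is smooth, does not change sign, and satisfies
\[
\int w_j=4\pi\kappa_j,\qquad |w_j|\le M\ve^{-2\alpha_j},\qquad \supp w_j\subset\big\{|x'-L^{-1/2}z_j(0)|\le M\ve^{\alpha_j}\big\}.
\]
Then, for small $\ve$ and $0\le\tau\le T$, the corresponding parts $w_j(\cdot,\tau/L)$ of the solution \eqref{hel} satisfy
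\[
\supp w_j\subset\Big\{\big|\sqrt L\,x'-z_j(\tau)\big|\le \frac C{\sqrt L}\Big\},\qquad
\int\big|\sqrt L\,x'-z_j(\tau)\big|\,|w_j|\,dx'\le C\,\frac{\log L}{L},
\]
with $C$ independent of $\ve$ and of the choice of the $w_j$.
\end{theorem}

Here too the sign condition is necessary, and any filament of any such configuration can be made to split. After a reflection we may assume that it has positive circulation.

\begin{theorem}\label{teo3}
In Theorem \ref{teo2} let $\kappa_1>0$ and $\alpha_1=1$. Let $\nu=1$ or $0<\nu<\nu_0$, and let $W_0$ be as in \eqref{profile}. There exist $p_2,p_3$ and $\tau_0,C>0$ such that the following holds if $w_1$ is replaced by
\[
\kappa_1\,\ve^{-2}\,W\big((x'-L^{-1/2}z_1(0))/\ve\big).
\]
For all small $\ve$ and $0\le\tau\le\tau_0$, in the variable $\sqrt L\,x'$, the three parts of $w_1(\cdot,\tau/L)$ are supported in discs of radius $C/\sqrt L$ whose centers are at mutual distances at least $\sqrt\tau/C$.
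\end{theorem}

For $\nu=1$ the three pieces carry the fractions $\frac23,\frac23,-\frac13$ of the circulation.

\medskip
The Cauchy problem for several filaments with cores of one sign has been studied in other regimes. Helices at fixed distances are treated in \cite{DLM}, and rings at distance $L^{-1/2}$ in \cite{DHLM}. The results closest to Theorem \ref{teo2} are \cite{BCM} for rings and \cite{CFQW} for helices. There the relative distance is $L^{-1}$, and for general configurations the supports are controlled for a short time.

The splitting starts from a classical planar mechanism: three point vortices with $\sum_{j<l}k_jk_l=0$ can expand self-similarly \cite{aref}. Grotto and Pappalettera \cite{GP} showed that such bursts of point vortices persist in an external field. Zbarsky \cite{Z} constructed planar Euler flows that follow the expansion for all time; see also \cite{ddmp}. After rescaling, his theorem is the analogue of Theorem \ref{teo3} for a single straight filament.

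This mechanism alone does not contradict \eqref{bin}, since it produces distances of order $\sqrt t\sim L^{-1/2}$. Moreover, for a ring it ceases to operate at distance $L^{-1}$. That is the size of the body of fluid which the ring carries along, and inside it the three pieces still travel together. The main point in Theorem \ref{teo1} is to show that the two weak pieces get out of this region. Curvature then sorts the pieces by their circulation.

\medskip
The paper is organized as follows. In Section \S\ref{sec2} we put rings and helices in a common form. In Section \S\ref{sec3} we localize cores of one sign from the scale $\ve$ up to macroscopic times. Energy gives concentration of most of the mass, as in \cite{T,BCM0}. The rest is controlled by iterating estimates for the mass in the tail, in the tradition of \cite{MP,ISG}; see also \cite{CFW}. Our iteration is quadratic, in the manner of De Giorgi, and runs along the level sets of a local stream function. It thereby exploits the fact, also central in \cite{Z}, that rotation about a core averages out the strain. Section \S\ref{sec4} is devoted to the expansion and escape of three vortices, and the theorems are proved in Section \S\ref{sec5}. Two technical proofs are deferred to Appendices \ref{appA} and \ref{appB}.

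\section{Preliminaries on the Biot--Savart kernel}\label{sec2}

From now on $x,y\in\C$ and $t$ denote rescaled variables. We write $x\cdot y=\re(\bar xy)$ and $x\wedge y=\im(\bar xy)$, regard gradients as complex numbers, and set
\[
K(x)=i\nabla\log|x|=i/\bar x .
\]
The unit of length is $\ell$, and the physical time is $\ell^2t$. There are two cases.

\medskip\noindent
{\bf (R) Rings.} We put $x_3+i(r-1)=\ell x$ and $\varpi=\ell^2\,\vec\omega\cdot\mathbf e_\phi/2\pi$, with
\[
\ell=\frac2L,\quad \sT=L,\quad \cU=\{|\re x|\le L,\ |\im x|\le\sqrt L\},\quad c(x)=\frac1{1+\ell\im x},\quad q(x)=2\im x .
\]
{\bf (H) Helices.} We put $x'=\ell x$ and $\varpi=\ell^2w/2\pi$. For a fixed number $M$ we let
\[
\ell=L^{-1/2},\quad \sT=1,\quad \cU=\{|x|\le M\},\quad c(x)=-\frac{ix}{2h^2},\quad q(x)=\frac{|x|^2}{2h^2}.
\]

In both cases $|c|+\sT|\nabla c|+|\nabla q|\le C$ on $\cU$. We also set
\[
\Lambda(\varrho)=\frac1L\log\frac1{\ell\varrho},\qquad
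K_p(x)=\sqrt{1+|p|^2}\;\frac{ix-(p\wedge x)\,p}{|x|^2+(p\wedge x)^2}\qquad(p\in\C).
\]
Let $S_p$ be the positive symmetric matrix with $|S_px|^2=(|x|^2+(p\wedge x)^2)/(1+|p|^2)$. Then $K_p=(\det S_p)^{-1}\,i\nabla\log|S_px|$, and hence
\begin{equation}\label{Sp}
S_pK_p(x)=K(S_px).
\end{equation}
Define $\cA(x,y)=K(x-y)$ in case (R), and $\cA(x,y)=K_p(x-y)$ with $p=i\ell(x+y)/2h$ in case (H). On $\cU\times\cU$ we have
\begin{equation}\label{Aprop}
\cA(x,y)=-\cA(y,x),\qquad |\cA(x,y)-K(x-y)|\le\frac C{L|x-y|},\qquad |\nabla\cA|\le\frac C{|x-y|^2}.
\end{equation}

\begin{lemma}\label{kernel}
In both cases \eqref{euler} takes the form
\begin{equation}\label{red}
\pp_t\varpi+\operatorname{div}(v\varpi)=0,\qquad v(x)=\int\mathcal K(x,y)\varpi(y)\,dy,
\end{equation}
and it conserves an energy $E=\iint\mathcal G(x,y)\varpi(x)\varpi(y)$. For $x,y\in\cU$ and $\Lambda=\Lambda(|x-y|)$,
\begin{align}
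\mathcal K(x,y)&=\cA(x,y)+c(y)\Lambda+O\big((1+|\Lambda|)/L\big),\label{Kexp}\\
\mathcal G(x,y)&=(L+q(x))\,\Lambda+O(1+|\Lambda|).\label{Gexp}
\end{align}
The function $c\,\varpi$ in case {\rm(R)}, and $\varpi$ in case {\rm(H)}, is constant along the trajectories of $v$.
\end{lemma}

\begin{proof} See Appendix \ref{appA}. \end{proof}

\section{The localization of the vorticity}\label{sec3}

We consider smooth solutions of \eqref{red} of the form
\[
\varpi=\sum_{j=1}^n\gamma_j\mu_j,\qquad \pp_t\mu_j+\operatorname{div}(v\mu_j)=0,
\]
where $\gamma_j\ne0$ and the $\mu_j$ are probability densities. Given $\alpha_j>0$, we put $\delta_j=\ve^{\alpha_j}/\ell$ and $\delta=\max_j\delta_j$. It is convenient to shift the initial time to $t_0=R^2\delta^2$, where $R$ is a large constant, and to write
\[
s=s(t)=\log(t/\delta^2).
\]
Let $B_j=\int x\mu_j$ and $B_{jk}=B_j-B_k$, and define
\[
\cH(B)=\sum_j\alpha_j\gamma_j^2\,q(B_j)-\sum_{j\neq k}\gamma_j\gamma_k\log|B_{jk}| .
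\]
We assume that at time $t_0$
\begin{equation}\label{data}
\mu_j\le M\delta_j^{-2},\qquad \operatorname{diam}\supp\mu_j\le M\delta_j,\qquad |B_j|\le M .
\end{equation}
The next result reduces the problem to a question about the centers $B_j$.

\begin{prop}\label{loc}
Given $n,\gamma_j,\alpha_j,M$ (and $h$), there are positive constants $A,C,R_0,c_0$ such that the following holds for $R\ge R_0$ and small $\ve$. Let $t_0<t_*\le\min\{M\sT,c_0L\}$. Assume \eqref{data}, and assume that on $[t_0,t_*]$
\begin{equation}\label{hyp}
|B_{jk}|\ge\sqrt t/M\quad(j\neq k),\qquad |\cH(B)|\le M,\qquad \operatorname{dist}(B_j,\C\setminus\cU)\ge1 .
\end{equation}
Then on this interval $\rho(t):=\sqrt{At/s}\le\frac12$,
\begin{equation}\label{supp}
\supp\mu_j\subset\{|x-B_j|\le2\rho\},\qquad \int|x-B_j|\,\mu_j\le C\rho/s,
\end{equation}
and, with a remainder bounded by $C(t^{-1/2}s^{-3/2}+L^{-1})$,
\begin{equation}\label{centers}
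\dot B_j=\alpha_j\gamma_j\,c(B_j)+\sum_{k\ne j}\gamma_k\big[\cA(B_j,B_k)+c(B_k)\Lambda(|B_{jk}|)\big]+\text{\rm remainder}.
\end{equation}
\end{prop}

The proof uses the following lemma, which we prove in Appendix \ref{appB}.

\begin{lemma}\label{DG}
For every $C_0$ there is $\eta>0$ with the following property. Let $\varrho,\bar t>0$ and $0<t''-t'\le\bar t$. Let $\mu$ be a smooth compactly supported probability density solving $\pp_t\mu+\operatorname{div}(v\mu)=0$ on $[t',t'']$. Let $\mathcal B(x,y)$ be an antisymmetric kernel with $|\mathcal B|\le C_0/|x-y|$ on the support of $\mu$. Let $\Phi(x,t)$ be smooth, with $\varrho|\nabla\Phi|+\varrho^2|D^2\Phi|\le C_0$. Assume that
\begin{itemize}
\item[(i)] $\Phi(\cdot,t')\le1$ on $\supp\mu(t')$;
\item[(ii)] $\int_{\{\Phi>0\}}\mu\le\eta\varrho^2/\bar t$ at all times;
\item[(iii)] $\pp_t\Phi+\nabla\Phi\cdot\big(v-\int_{\{\Phi>0\}}\mathcal B(\cdot,y)\mu(y)\,dy\big)\le\eta/\bar t$ on $\supp\mu\cap\{\Phi\ge1\}$.
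\end{itemize}
Then $\Phi\le3$ on $\supp\mu(t)$ for all $t\in[t',t'']$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{loc}]
In this proof the constants $C$ do not depend on $A$, $R$, $c_0$. We shall first choose $A\ge1$ large, then $R_0$ large and $c_0$ small. Since $\rho^2/t\le A/\log R^2$ and $\rho^2\le CAc_0$, both quantities can then be made as small as we wish. Note also that $s\le CL$.

In Steps 1 and 2 we suppose that the inclusion in \eqref{supp} holds up to the time considered. In Step 3 we prove that inclusion.

\medskip\noindent{\it Step 1. Concentration.}
The supports lie in $\cU$ and are at mutual distances at least $|B_{jk}|/2$. By Lemma \ref{kernel}, $\mu_j\le C\delta_j^{-2}$. Since $\Lambda(\varrho)=\alpha_j-L^{-1}\log(\varrho/\delta_j)$, we have for $x\in\cU$
\begin{equation}\label{logs}
\int\log_+\frac{\delta_j}{|x-y|}\,\mu_j(y)\,dy\le C,\qquad \int|\Lambda(|x-y|)|\,\mu_j(y)\,dy\le C .
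\end{equation}
In $\dot B_j=\int v\mu_j$ the term $\iint\cA\,\mu_j\mu_j$ vanishes by antisymmetry. Therefore
\begin{equation}\label{speed}
|\dot B_j|\le C(1+t^{-1/2}).
\end{equation}

If $x,y$ belong to different supports, then $q(x)\Lambda(|x-y|)$ is bounded. Indeed, for $t\le1$ both factors are bounded, by \eqref{data}, \eqref{hyp} and \eqref{speed}. For $t\ge1$ we have $|q|\le C\sqrt L$ and $|\Lambda|\le CL^{-1}\log L$. Let
\[
\mathcal D_j=\iint\log_+\frac{|x-y|}{\delta_j}\,\mu_j(x)\mu_j(y)\ \ge0 .
\]
From \eqref{Gexp} and \eqref{logs} we obtain
\[
E=L\sum_j\alpha_j\gamma_j^2+\log\frac1\ell\sum_{j\ne k}\gamma_j\gamma_k+\cH(B)-\sum_j\gamma_j^2\Big(1+\frac{q(B_j)}L\Big)\mathcal D_j+O(1).
\]
Now $E$ is conserved, $\cH$ is bounded, and $\mathcal D_j(t_0)\le\log M$. Hence $\mathcal D_j\le C$. The function $\varrho/(1+\log_+(\varrho/\delta_j))$ is increasing in $\varrho$, and $\log(\rho/\delta_j)\ge s/4$. Thus
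\begin{equation}\label{moment}
\int|x-B_j|\,\mu_j\le\iint|x-y|\,\mu_j\mu_j\le\frac{C\rho}{\log(\rho/\delta_j)}\le\frac{C\rho}s .
\end{equation}

\medskip\noindent{\it Step 2. The centers.}
By Step 1, $\iint\Lambda(|x-y|)\mu_j\mu_j=\alpha_j+O(1/L)$. Between different supports, $\Lambda(|x-y|)=\Lambda(|B_{jk}|)+O(1/L)$. Replacing $x,y$ by the corresponding centers in $c(y)$ and in the cross terms $\cA(x,y)$ costs $O(\rho/(st))$, by \eqref{Aprop}, \eqref{moment} and $t\le M\sT$. So \eqref{centers} holds with a remainder $O(\rho/(st)+1/L)$. This has the stated size once $A$ is fixed.

\medskip\noindent{\it Step 3. The supports.}
Suppose that at a time $t'=2^mt_0$ every support lies within $\varrho:=\rho(t')$ of its center. This holds for $m=0$ if $R_0$ is large. Let $t''\le\min\{2t',t_*\}$ be such that the supports lie within $2\varrho$ of the centers on $[t',t'']$. We claim that they then lie within $\frac54\varrho$. Since $\rho(2t')\ge\frac54\rho(t')$, continuity and induction on $m$ will finish the proof.

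Fix $j$ and write $\xi=x-B_j$. For $\varrho\le|\xi|\le2\varrho$ we have
\[
\int\Big|\log\frac{\varrho}{|x-y|}\Big|\,\mu_j(y)\,dy\le C .
\]
Indeed, the integrand is bounded where $|y-B_j|\le\varrho/2$. The remaining mass is at most $C/\log(\varrho/\delta_j)$ by \eqref{moment}, and there the integrand is at most $\log(\varrho/\delta_j)+\log_+(\delta_j/|x-y|)$. Hence, for such $x$,
\[
\int c(y)\Lambda(|x-y|)\mu_j(y)\,dy=c(B_j)\Lambda(\varrho)+O\Big(\frac{\varrho}{st}+\frac1L\Big).
\]
We treat the other cores as in Step 2, replace $\cA$ by $K$ in their contribution, and subtract \eqref{centers}. The terms $c(B_k)\Lambda(|B_{jk}|)$ cancel. The errors $\varrho/(st)$, $1/L$ and $1/(L\sqrt t)$ are all $O(1/(s\varrho))$. We get
\begin{equation}\label{rel}
v(x)-\dot B_j=\gamma_j\int\cA(x,y)\mu_j(y)\,dy+\gamma_j\,i\nabla f(\xi,t)+O\Big(\frac1{s\varrho}\Big),
\end{equation}
where
\[
f(\xi,t)=\big(\alpha_j-\Lambda(\varrho)\big)\,\xi\cdot ic(B_j)+\sum_{k\ne j}\frac{\gamma_k}{\gamma_j}\Big[\log\frac{|\xi+B_{jk}|}{|B_{jk}|}-\frac{\xi\cdot B_{jk}}{|B_{jk}|^2}\Big].
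\]
By \eqref{hyp}, \eqref{speed} and $t\le M\sT$, for $|\xi|\le2\varrho$ we have
\begin{equation}\label{fsmall}
|f|+\varrho|\nabla f|+\varrho^2|D^2f|+t|\pp_tf|\le C(\varrho+\varrho^2/t),
\end{equation}
and we may assume that the right-hand side is less than $1/100$.

Fix a smooth function $\Theta$ which vanishes on $[0,\frac12]$, is strictly increasing on $[\frac12,\frac32]$, equals $4$ on $[\frac32,\infty)$, and satisfies $\Theta(1.1)=1$ and $\Theta(1.2)=3$. Put
\[
\Phi(x,t)=\Theta\big(|\xi|\,e^{f(\xi,t)}/\varrho\big)\quad\text{for }|\xi|\le2\varrho,\qquad \Phi=4\quad\text{otherwise}.
\]
We apply Lemma \ref{DG} with $\mu=\mu_j$, $\mathcal B=\gamma_j\cA$ and $\bar t=t'$. The constant $C_0$ depends only on $\gamma_j$, and (i) is clear. On $\{\Phi>0\}$ we have $|\xi|\ge\varrho/4$. By \eqref{moment} this set has mass at most $C/s\le C\varrho^2/(At')$, which gives (ii) for large $A$.

If $\Phi(x,t)\ge1$ then $|\xi|\ge\varrho$, while $|y-B_j|\le0.6\varrho$ on $\{\Phi=0\}$. For such $x$ in the support, \eqref{Aprop} and \eqref{moment} give
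\[
\int_{\{\Phi=0\}}\cA(x,y)\mu_j(y)\,dy=K(\xi)+O\Big(\frac1{s\varrho}\Big).
\]
The vector $K(\xi)+i\nabla f=i\nabla(\log|\xi|+f)$ is orthogonal to $\nabla\Phi$. By \eqref{rel} and \eqref{fsmall}, the left-hand side of (iii) is therefore at most
\[
C|\pp_tf|+\frac C{s\varrho^2}\le\frac C{t'}\Big(\varrho+\frac{\varrho^2}{t'}+\frac1A\Big).
\]
This gives (iii) with our choice of constants. Thus $\Phi\le3$ on the support, which implies $|\xi|\le\frac54\varrho$ there. The claim is proved.
\end{proof}

\section{The three-vortex system}\label{sec4}

Let $\nu'=\nu/(1+\nu)$ and $(\gamma_1,\gamma_2,\gamma_3)=(1,\nu,-\nu')$. This vector is proportional to $(k_1,k_2,k_3)$, and $\sum_{j<k}\gamma_j\gamma_k=0$. For rings with $\alpha_j=1$, the limit of \eqref{centers} is
\begin{equation}\label{MN}
\dot B_j=\gamma_j+\sum_{k\neq j}\gamma_kK(B_{jk}),
\end{equation}
a system introduced by Marchioro and Negrini \cite{MN}. In the variables
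\[
z=B_2-B_1,\qquad D=(B_2-B_3)/\nu,
\]
it becomes
\begin{equation}\label{zD}
\begin{aligned}
\dot z&=(1+\nu)K(z)-\nu'K(z-\nu D)-\frac{K(D)}{1+\nu}+e_1,\\
\dot D&=-\frac{i\bar D}{\bar z(\bar z-\nu\bar D)}+\frac{K(D)}{1+\nu}+e_2,
\end{aligned}
\end{equation}
with $e=(e_1,e_2)$ equal to $e^\nu:=(\nu-1,\,2-\nu')$. This system is regular at $\nu=0$. We shall also consider it with other continuous functions $e(t)$. The choice $e=0$ gives the planar point vortex system.

\subsection{The expansion}
Let $\lambda=D/z$. When $e=0$ we have
\[
\bar z\dot z=F(\lambda):=i\Big[1+\nu-\frac{\nu'}{1-\nu\bar\lambda}-\frac1{(1+\nu)\bar\lambda}\Big].
\]
The classical first integrals $\sum\gamma_j\gamma_k|B_{jk}|^2$ and $\sum\gamma_j\gamma_k\log|B_{jk}|$ are then, up to constants, $|z|^2m(\lambda)$ and $g(\lambda)$, where
\[
m(\lambda)=1+2\re\lambda-\nu(1+\nu)|\lambda|^2,\qquad g(\lambda)=-\frac1\nu\log|1-\nu\lambda|-\log|\lambda| .
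\]
At $\nu=0$ the second formula means $g=\re\lambda-\log|\lambda|$. We shall use the two points
\begin{equation}\label{pairs}
(\nu_*,\lambda_*)=\big(0,-\tfrac12+i\beta\big)\quad\text{with }\beta\ge1,\qquad\text{and}\qquad (\nu_*,\lambda_*)=\big(1,\tfrac i{\sqrt2}\big).
\end{equation}
At the first, $F=i(1-\lambda_*/|\lambda_*|^2)$, $\nabla m=2$ and $\nabla g=1-\lambda_*/|\lambda_*|^2$. At the second, $F=(\sqrt2+5i)/3$, $\nabla m=2-2\sqrt2\,i$ and $\nabla g=(2-4\sqrt2\,i)/3$. In both cases $m=0$, the two gradients are independent, $\im F>1$, and $F_*:=\re F>0$.

\begin{lemma}\label{burst}
For each point in \eqref{pairs} there is $\eta_0>0$ with the following property. Let $(z,D)$ solve \eqref{zD} on $[t_0,t_*]$, where $t_0>0$, and suppose that each of the numbers
\[
|\nu-\nu_*|,\qquad|\lambda(t_0)-\lambda_*|,\qquad\big||z(t_0)|^2/t_0-2F_*\big|,\qquad\int_{t_0}^{t_*}t^{-1/2}|e|\,dt
\]
is at most $\eta_0$. Then on this interval
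\begin{equation}\label{ss}
|\lambda-\lambda_*|\le\tfrac12,\qquad F_*t\le|z|^2\le3F_*t,
\end{equation}
and $\arg z(t)-\arg z(t_0)\ge(6F_*)^{-1}\log(t/t_0)-1$.
\end{lemma}

\begin{proof}
Choose a disc about $\lambda_*$, of radius at most $\frac12$, on which, uniformly for $\nu$ near $\nu_*$, the map $(m,g)$ is bi-Lipschitz, $|\re F-F_*|\le F_*/4$ and $\im F\ge\frac12$. As long as $\lambda$ stays in this disc and $F_*t\le|z|^2\le3F_*t$, we have
\[
\frac d{dt}|z|^2=2\re F+O(\sqrt t\,|e|),\qquad \frac d{dt}\big(|z|^2m\big)=O(\sqrt t\,|e|),\qquad \frac{dg}{dt}=O(|e|/\sqrt t).
\]
The integral of $\sqrt t\,|e|$ up to time $t$ is at most $\eta_0t$. Hence
\[
\big||z|^2/t-2F_*\big|\le F_*/2+C\eta_0,\qquad |m(\lambda)-m(\lambda_*)|+|g(\lambda)-g(\lambda_*)|\le C\eta_0 .
\]
For small $\eta_0$ this improves the assumed bounds, and \eqref{ss} follows by continuity. The last assertion follows from $\frac d{dt}\arg z=\im F/|z|^2+O(|e|/\sqrt t)$.
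\end{proof}

\subsection{The escape}
Consider the open set
\[
\cR=\{\re z<-100,\quad \re D>100,\quad |D|<10\,|\re z|\}.
\]
In $\cR$ we have $|z-\nu D|\ge|\re z|$. If $|e-e^0|\le1/10$, then \eqref{zD} gives there
\begin{equation}\label{Rinv}
\re\dot z\le-\tfrac12,\qquad \re\dot D\ge1,\qquad|\dot D|\le3 .
\end{equation}
So $\cR$ is forward invariant, and in it all three mutual distances grow linearly. We show that expanding solutions with a suitable phase reach $\cR$.

\begin{prop}\label{escape}
There is $\beta\ge1$ with the following property. Let $\lambda_*=-\frac12+i\beta$, let $0<r_1<r_2\le\beta^{-2}$, and put
\[
\mathcal C=\{(z,D):\ r_1\le|z|\le r_2,\ |D/z-\lambda_*|\le\tfrac12\}.
\]
Then there exist a compact set $\mathcal S\subset\mathcal C$, a compact set $\mathcal Z\subset\{z\ne0,\ D\neq0\}$, and numbers $\eta_1,T_1>0$ such that:
\begin{itemize}
\item[(a)] every continuous path in $\mathcal C$ along which $\arg z$ is unbounded meets $\mathcal S$;
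\item[(b)] if $\nu\le\eta_1$ and $|e-e^0|\le\eta_1$, every solution of \eqref{zD} starting in $\mathcal S$ stays in $\mathcal Z$ until it enters $\cR$, which it does within time $T_1$.
\end{itemize}
\end{prop}

\begin{proof}
By compactness and continuous dependence, it suffices to find a compact $\mathcal S$ satisfying (a), all of whose orbits reach $\cR$ when $\nu=0$ and $e=e^0$. In this proof we write $z=x+iy$ with $x,y$ real. The constants $c,C$ are positive and absolute unless we say otherwise. The system is
\begin{equation}\label{ray}
\dot z=u(z)-K(D),\qquad \dot D=-\frac{i\bar D}{\bar z^2}+K(D)+2,
\end{equation}
where
\[
u=K(z)-1=i\nabla\psi,\qquad \psi=\log|z|+y+1 .
\]
The field $u$ has a single zero, a saddle at $-i$, and $|u|=d/|z|$ with $d=|z+i|$. In the unit disc $\psi$ increases along rays. The boundary of $\Omega=\{|z|<1,\ \psi<0\}$ is a homoclinic loop of $u$, described counterclockwise.

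Define real numbers $a,b$ by $\bar uD=b|u|^2-ia$, and put $\Sigma=\re\big(-i\bar D/(D\bar z^2)\big)$. Direct differentiation gives
\begin{equation}\label{ids}
\frac d{dt}\log|D|=\Sigma+2\re\frac1D,\qquad \dot a+\dot\psi=\Sigma+2\re\frac1z,\qquad \dot y=\re\frac1z-\re\frac1D,
\end{equation}
and, since $b=\re(D/u)$,
\begin{equation}\label{bpsi}
\dot\psi=\frac{b|u|^2}{|D|^2},\qquad \dot b=-(2a-1)Q+\frac a{|uD|^2}+2\re\frac1u,\qquad Q=\frac{(1+y)^2-x^2}{d^4}.
\end{equation}
In particular $0\le b\dot\psi\le1$. By \eqref{ids}, the quantity $a+\psi-2y-\log|D|$ is conserved. Equivalently,
\begin{equation}\label{cons}
|D|\,e^{-a}=\beta'\,|z|\,e^{-y}
\end{equation}
with $\beta'$ constant on each orbit. On $\mathcal C$ we have $a+ib|u|^2=\lambda(1-iz)$. So for large $\beta$ we have initially $|a|\le2$ and $b>0$, and $c\beta\le\beta'\le C\beta$. Since $|a|\le|u||D|$, identity \eqref{cons} shows that
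\begin{equation}\label{Dlarge}
|D|\to\infty\ \text{ as }\beta\to\infty,\ \text{ uniformly while $z$ is in a fixed compact subset of }\C\setminus\{0\}.
\end{equation}

\medskip\noindent{\it Step 1. The orbit spirals out to the loop.}
In $\Omega$ put $\zeta=1+y\in(0,2)$. Then $x^2\le e^{-2\zeta}-(1-\zeta)^2$, so that
\[
\zeta^2-x^2\ge1-2\zeta+2\zeta^2-e^{-2\zeta}\ge c\zeta^3 .
\]
Hence $d\le\sqrt2\,\zeta$ and $Q\ge c/d$. Let $\tilde b=be^{-2\psi}$. In $\Omega$ we have $d\le2$ and $1/|u|\le1/d$, so \eqref{bpsi} gives
\[
e^{2\psi}\,\frac{d\tilde b}{dt}=-Q\,(2a+O(1))\qquad\text{if }|a|\ge1 .
\]
Thus there is an absolute $a_0\ge2$ such that $\tilde b$ increases when $a<-a_0$ and decreases when $a>a_0$. On the other hand, \eqref{cons} can be written as
\begin{equation}\label{star}
e^{4y+4}\,d^4\,\tilde b^2+a^2=\beta'^2d^2e^{2a-2y}.
\end{equation}

Let $\Omega_\beta=\{z\in\Omega:\ \psi<-(A_0/\beta)^2\}$. On its closure $d\ge cA_0/\beta$. Fix the absolute constant $A_0$ so large that there, whenever $a\ge-a_0$, the term $a^2$ is at most half of the right-hand side of \eqref{star}. Then in $\overline\Omega_\beta$
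\[
a\ge-a_0\ \Longrightarrow\ |\tilde b|\ge c_1\beta,\qquad\qquad a\le a_0\ \Longrightarrow\ |\tilde b|\le C\beta/d\le C_1\beta^2 .
\]
It follows that the bounds
\begin{equation}\label{bb}
c_1\beta\le\tilde b\le C_1\beta^2
\end{equation}
hold initially and persist while $z\in\overline\Omega_\beta$. So $\psi$ increases, and $z$ stays away from $0$. By \eqref{star} and \eqref{cons}, $a$ is bounded and $D$ stays in a compact subset of $\C\setminus\{0\}$. Consequently $\dot\psi$ has a positive lower bound, depending on $\beta$ and $r_1$.

Every orbit from $\mathcal C$ therefore reaches $\pp\Omega_\beta$, and does so transversally. The increment of $\arg z$ up to that moment is a continuous, hence bounded, function on $\mathcal C$. We let $\mathcal S$ be the set of points of $\mathcal C$ whose orbit reaches $\pp\Omega_\beta$ on the positive imaginary axis. This set is compact, and (a) follows from the intermediate value theorem.

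\medskip\noindent{\it Step 2. The orbit crosses the loop.}
Take an orbit from $\mathcal S$ and restart time when it reaches $\pp\Omega_\beta$. At that moment, by \eqref{bb} and \eqref{star}, both $b$ and $|D|$ lie in $[c\beta,C\beta^2]$. In particular $b\psi\ge-C_2$ with $C_2$ absolute.

Let $z^0(t)$ be the orbit of $u$ starting at the top of $\pp\Omega$. It tends to $-i$ as $t\to\infty$. Fix $T_*\ge C_2+4$ and let $\beta\to\infty$; in this step constants may depend on $T_*$. On $[0,T_*]$, as long as $z$ is close to $z^0$ and $|D|\ge1$, we have $|\dot D|\le C|D|$. Hence $c\beta\le|D|\le C\beta^2$ and $z=z^0+o(1)$ on the whole interval. Then $a=O(\log\beta)$ by \eqref{cons}, and $\dot b=O(\log\beta)$ by \eqref{bpsi}. It follows that
\[
b=b(0)(1+o(1)),\qquad D=b\,u\,(1+o(1)),\qquad b(0)\,\dot\psi=1+o(1).
\]
Therefore $b\psi\ge3$ at time $T_*$ if $\beta$ is large.

\medskip\noindent{\it Step 3. The orbit passes the saddle.}
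Near $-i$ we have $u=i\,\overline{(z+i)}+O(d^2)$. The orbit $z^0$ arrives in the direction $\mathsf e_s=(1-i)/\sqrt2$, and the unstable direction pointing away from the loop is $\mathsf e_u=-i\mathsf e_s$. Let $G$ be the signed distance to the local stable manifold, positive on the side of $\mathsf e_u$. Let $\tilde G$ be a signed distance to the local unstable manifold. For a small absolute $\sigma$, put
\[
V=\{|G|\le\sigma,\ |\tilde G|\le\sigma/2\}.
\]
Write $D=|D|e^{i\vartheta}\mathsf e_s$, so that $-K(D)=e^{i\vartheta}\mathsf e_u/|D|$. We denote by $\epsilon$ any quantity that is $O(\sigma+1/|D|)$; it is small by \eqref{Dlarge}. In $V$, system \eqref{ray} gives
\[
\dot G=(1+\epsilon)G+\frac{\cos\vartheta+\epsilon}{|D|},\qquad \frac{\dot D}D=-e^{-2i\vartheta}+\epsilon .
\]
Hence $\vartheta$ and $Z=G|D|$ satisfy
\[
\dot\vartheta=\sin2\vartheta+\epsilon,\qquad \dot Z=(2\sin^2\vartheta+\epsilon)Z+\cos\vartheta+\epsilon .
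\]
We have $4\sin^2\vartheta+\cos\vartheta\ge1$ for $|\vartheta|\le3\pi/4$. Therefore the set $\{Z\ge2,\ |\vartheta|\le3\pi/4\}$ is forward invariant while $z\in V$. In this set $\dot G\ge G/3$. Moreover $\frac d{dt}\tilde G=-(1+\epsilon)\tilde G+O(1/|D|)$, so for large $\beta$ the orbit cannot leave $V$ through $|\tilde G|=\sigma/2$.

We now fix $T_*$ so large that $z^0(T_*)$ is an interior point of $V$ on the local stable manifold. At that point $\nabla\psi=|u|\nabla G$. By Step 2, at time $T_*$ we have $Z=b\psi\,(1+o(1))\ge2$ and $\vartheta=O(\sigma)+o(1)$. Thus the orbit leaves $V$ in finite time through the side $G=\sigma$.

\medskip\noindent{\it Step 4. The orbit goes to infinity.}
That side is a compact subset of the quadrant $\{x<0,\ y<-1\}$. Along the orbits of $u$ in this quadrant, $y$ decreases, $|z|$ increases, and $\dot x\le|z|^{-1}-1<0$. By \eqref{Dlarge}, for large $\beta$ our orbit therefore reaches a point with $x\le-10$, $|z|\le C$ and $D_0:=|D|>4$. We restart time there.

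While $|D|\ge4$ we have $\dot x\le-\frac12$, so that $|z|\ge10+t/2$ and $\int|z|^{-2}dt\le\frac15$. By \eqref{ids},
\[
\Big|\frac d{dt}|D|\Big|\le\frac{|D|}{|z|^2}+2,\qquad \frac d{dt}\big(2y+\log|D|\big)\le\frac{2x+1}{|z|^2}<0 .
\]
Suppose that $|D|=4$ at a first time $t$. The first inequality gives $D_0\le C(1+t)\le C|z(t)|$, and the second gives $e^{-y(t)}\ge cD_0^{-1/2}$. The right-hand side of \eqref{cons} is then at least $c\beta$, while the left-hand side is at most $4e^5$. For large $\beta$ this is impossible.

Hence $|D|>4$ for all times, and the first inequality gives $|D|=O(t)$ as $t\to\infty$. Then $\dot D=2+K(D)+O(1/t)$, which implies $D/t\to2$ and $z/t\to-1$. So the orbit enters $\cR$.
\end{proof}

\section{Proofs of the main results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{teo1}]
We work in case (R), with $n=3$ and $\alpha_j=1$. Multiplying the vorticity by a positive constant only rescales time, so we may assume that $(\gamma_1,\gamma_2,\gamma_3)=(1,\nu,-\nu')$.

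\medskip\noindent{\it Choice of the constants.}
Take $\beta$ from Proposition \ref{escape}, and $\eta_0$ from Lemma \ref{burst} for the first point in \eqref{pairs}. Fix $t_1\in(0,1)$ with $3F_*t_1\le\beta^{-4}$ and $12\sqrt{t_1}\le\eta_0$. Apply Proposition \ref{escape} with $r_1^2=F_*t_1$ and $r_2^2=3F_*t_1$; we may assume $\eta_1\le1/10$. Choose $\nu_0\le\min\{\eta_0,\eta_1/4\}$ so that $\nu_0|D|\le|z|/2$ on $\mathcal C\cup\mathcal Z$.

Now fix $\nu<\nu_0$ and $W_0$, and put
\begin{equation}\label{points}
p_2=R\sqrt{2F_*},\qquad p_3=(1-\nu\lambda_*)\,p_2 .
\end{equation}
Then $z(t_0)=e^{i\theta}\sqrt{2F_*t_0}$ and $\lambda(t_0)=\lambda_*$. For small $\ve$, condition \eqref{data} holds with a constant depending only on $W_0$.

Below, $C_\nu$ denotes constants that do not depend on $M$, $R$, $\ve$ or $\theta$. We take $M$ large compared with these, then $R$ large, and then $\ve$ small. In each of three stages we show that if \eqref{hyp} holds up to some time, then it holds there with strict inequalities. By continuity it then holds throughout the stage.

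Let $E_j$ be the difference between $\dot B_j$ and the right-hand side of \eqref{MN}. Then $(z,D)$ solves \eqref{zD} with $|e-e^\nu|\le C_\nu\sum_j|E_j|$. Since $c$ is real, Proposition \ref{loc} gives
\begin{equation}\label{Ej}
|E_j|\le\frac C{t^{1/2}s^{3/2}}+C\,\frac{|\log t|+\log L+|\im B_j|}L,\qquad |\im E_j|\le\frac C{t^{1/2}s^{3/2}}+\frac CL .
\end{equation}
Here $C$ depends on $M$ but not on $R$, and $|\im B_j|\le\sqrt L$.

\medskip\noindent{\it First stage: $t_0\le t\le t_1$.}
Since $ds=dt/t$, estimate \eqref{Ej} gives
\[
\int t^{-1/2}|E_j|\,dt\le C(\log R)^{-1/2}+o(1)\qquad\text{as }\ve\to0 .
\]
Also $\int_0^{t_1}t^{-1/2}|e^\nu|\,dt\le\eta_0/2$. So Lemma \ref{burst} applies and \eqref{ss} holds. The three distances $|B_{jk}|$ lie between $\sqrt t/C_\nu$ and $C_\nu\sqrt t$, and integrating $\dot B_j$ gives $|B_j|\le C_\nu$. Because $\sum_{j\neq k}\gamma_j\gamma_k=0$, we also have $|\cH|\le C_\nu$. This improves \eqref{hyp}, and at time $t_1$ the state $(z,D)$ belongs to $\mathcal C$.

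This state depends continuously on $(\ve,\theta)$, since smooth solutions of \eqref{euler} depend continuously on their data. So does the increment $I(\ve,\theta)$ of $\arg z$ over $[t_0,t_1]$, and $\arg z(t_1)=\theta+I(\ve,\theta)$. The function $I$ is periodic in $\theta$. By Proposition \ref{escape}(a), for each small $\ve$ there is therefore an angle $\theta_\ve$ such that
\[
(z,D)(t_1)\in\mathcal S .
\]
By Lemma \ref{burst}, $I(\ve,0)\to\infty$ as $\ve\to0$. Applying (a) to the path parametrized by $\ve\in(0,\ve']$, for any small $\ve'$, we see that $\theta_\ve=0$ is possible along a sequence $\ve\to0$. From now on $\theta=\theta_\ve$.

\medskip\noindent{\it Second stage.}
For $t\ge t_1$ we have $s\ge L$. So \eqref{Ej} gives $|E_j|\le CL^{-1/2}$ and $|\im E_j|\le C/L$, and in particular $|e-e^0|\le\eta_1$. By Proposition \ref{escape}(b), the state stays in $\mathcal Z$ until it enters $\cR$, at a time $t_2\le t_1+T_1$. Up to that time $|B_{jk}|\ge1/C_\nu$ and $|B_j|+|\cH|\le C_\nu$, which again improves \eqref{hyp}.

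\medskip\noindent{\it Third stage: $t_2\le t\le c_2L$,} where $c_2\le c_0$ is small.
By \eqref{Rinv} the state remains in $\cR$, and $|B_{jk}|\ge t/C_\nu$. Hence
\[
|\re B_j|\le C_\nu(1+t)\le L/2,\qquad |\im B_j|\le C\log L .
\]
The function $\cH$ is conserved by \eqref{MN}, and $\nabla_{B_j}\cH=2i\gamma_j^2+O(1/t)$. Therefore
\[
\Big|\frac{d\cH}{dt}\Big|=\Big|\sum_j\nabla_{B_j}\cH\cdot E_j\Big|\le\frac CL+\frac C{t\sqrt L}.
\]
So $\cH$ changes by at most $Cc_2+o(1)\le1$, and \eqref{hyp} persists up to $t=c_2L$.

In this stage $\dot B_j=\gamma_j+O(t^{-1}+L^{-1}\log L)$. We conclude that $B_j=\gamma_j(t-t_0)+O(\log L)$ on all of $[t_0,c_2L]$, and by \eqref{supp} the support of $\mu_j$ lies within distance $1$ of $B_j$. In the original variables, the ring of circulation $2\pi\gamma_j$ thus moves with speed $\gamma_j/\ell=\gamma_jL/2$, up to an error $O(L^{-1}\log L)$ in position, for a time of order $1/L$. Restoring the circulations $4\pi k_j$ gives the speeds $k_jL$.
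\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
We use case (H), with $n=N$, $\gamma_j=2\kappa_j$ and $t=t_0+\tau$. For $X_j=e^{is/h}z_j$, system \eqref{KMD} reads
\[
\dot z_j=\alpha_j\gamma_j\,c(z_j)+\sum_{k\ne j}\gamma_kK(z_j-z_k).
\]
As long as $\max_j|B_j-z_j|$ is less than a quarter of the least distance between the $z_j$ on $[0,T]$, and less than $1$, conditions \eqref{data} and \eqref{hyp} hold with a fixed, larger $M$. We take $R=R_0$. In \eqref{centers} we then have $\Lambda(|B_{jk}|)=O(L^{-1}\log L)$ and $\cA(B_j,B_k)=K(B_{jk})+O(1/L)$. Splitting the range at $t=\delta$, we find
\[
\sup_{t_0\le t\le T+1}\ t^{1/2}s^{-3/2}+\int_{t_0}^{T+1}t^{-1/2}s^{-3/2}\,dt\le CL^{-3/2}.
\]
Gronwall's inequality gives $|B_j-z_j|\le CL^{-1}\log L$, and by continuity this holds for all $\tau\le T$. Since $\rho\le CL^{-1/2}$, both assertions follow from \eqref{supp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
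We use case (H) with $n=N+2$, and give the labels $1,2,3$ to the three parts of $w_1$. After rescaling time their circulations are $(1,\nu,-\nu')$. Take the first point in \eqref{pairs}, with $\beta$ as above, if $\nu<\nu_0$, and the second point if $\nu=1$. Define $p_2,p_3$ by \eqref{points}. Let $p=i\ell z_1(0)/h$, and form $(z,D)$ from the points $S_pB_1,S_pB_2,S_pB_3$. Note that $S_p=\mathrm{Id}+O(1/L)$.

Since $\sum_{j<k\le3}\gamma_j\gamma_k=0$, we can fix $M$, independently of $R$, so that \eqref{hyp} holds strictly whenever $t\le1$, \eqref{ss} holds, and all centers are within a small fixed distance of their initial positions.

Suppose that \eqref{hyp} holds up to a time $t_*\le T_0$, where $T_0$ is small. By \eqref{speed} every center has moved by $O(\sqrt t)$. So the other filaments remain at a fixed distance from the first three, and $\cA(B_j,B_k)=K_p(B_{jk})+O(1/L)$ for $j,k\le3$. By \eqref{centers} and \eqref{Sp}, the pair $(z,D)$ solves \eqref{zD} with $|e|\le C(1+t^{-1/2}s^{-3/2})$. Hence
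\[
\int_{t_0}^{t_*}t^{-1/2}|e|\,dt\le C\sqrt{T_0}+C(\log R)^{-1/2}\le\eta_0
\]
if $T_0$ is small and $R$ is large. Lemma \ref{burst} gives \eqref{ss}, so \eqref{hyp} persists up to $T_0$. The theorem now follows from \eqref{hyp} and \eqref{supp}.
\end{proof}

\appendix

\section{}\label{appA}

\begin{proof}[Proof of Lemma \ref{kernel}]
Here $x,y$ are the unscaled planar variables and $d=x-y$. We denote by $\mathsf k/2\pi$ and $\mathsf g/2\pi$ the kernels of the velocity and of the stream function. The rescaled kernels are $\ell\,\mathsf k(\ell\,\cdot,\ell\,\cdot)$ and $\mathsf g(\ell\,\cdot,\ell\,\cdot)$. In both cases $\mathsf g$ is symmetric and the velocity is orthogonal to the gradient of the stream function, so $E$ is conserved.

\medskip\noindent{\it Rings.}
The azimuthal vorticity satisfies a continuity equation in the $(x_3,r)$ half-plane, and its quotient by $r$ is transported. With $r=1+\im x$ and $r'=1+\im y$ we have
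\[
\mathsf k=-\frac ir\nabla_x\mathsf g,\qquad \mathsf g=\sqrt{rr'}\;\mathsf F\Big(\frac{|d|^2}{rr'}\Big),\qquad \mathsf F(\sigma)=\int_0^\pi\frac{\cos\phi\,d\phi}{\sqrt{2-2\cos\phi+\sigma}} .
\]
For bounded $\sigma$ one has $\mathsf F=-\frac12\log\sigma+O(1)$ and $\mathsf F'=-\frac1{2\sigma}+O(1+|\log\sigma|)$; see \cite[Section 2]{FS}. Hence, for $r,r'\in[\frac12,2]$ and bounded $d$,
\begin{equation}\label{ringG}
\mathsf g=r\log\frac1{|d|}+O(1),\qquad \mathsf k=K(d)+\frac1{2r'}\log\frac1{|d|}+O(1).
\end{equation}
Rescaling gives \eqref{Kexp} and \eqref{Gexp}.

\medskip\noindent{\it Helices.}
The function $w$ is transported by the divergence-free planar field $\mathbf u'-(ix/h)\mathbf u_3$, evaluated at $x_3=0$; see \cite{GZ1}. The field \eqref{hel} is the superposition, with weight $w(y)\,dy$, of the helices $(Y(\sigma),\sigma)$, where $Y=e^{i\sigma/h}y$. With $\Delta^2=|x-Y|^2+\sigma^2$, the Biot--Savart law gives
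\[
\mathsf k=\frac12\int_\R\Big[i(x-Y+\sigma Y')-\frac{ix}h\,Y'\wedge(x-Y)\Big]\frac{d\sigma}{\Delta^3}.
\]
The improper integral
\[
\mathsf g=\frac12\int_\R\Big[\frac{1+x\cdot Y/h^2}{\Delta}-\frac1{\sqrt{1+\sigma^2}}\Big]d\sigma
\]
is symmetric in $x,y$. One integration by parts, using $Y/h^2=-Y''$, shows that $\mathsf k=-i\nabla_x\mathsf g$.

Let $|x|,|y|\le M\ell$. The range $|\sigma|\ge1$ contributes $O(\ell)$ to $\mathsf k$ and $O(1)$ to $\mathsf g$. For $|\sigma|\le1$ put $p=iy/h$, $P=1+|p|^2$ and $\Delta_0^2=|d-p\sigma|^2+\sigma^2$. Then $\Delta_0^2$ is comparable to $|d|^2+\sigma^2$, and
\begin{gather*}
\Delta=\Delta_0(1+O(\ell\Delta_0)),\qquad x-Y+\sigma Y'=d-\frac{y\sigma^2}{2h^2}+O(\ell|\sigma|^3),\\
Y'\wedge(x-Y)=p\wedge d+O(\ell|\sigma||d|+\ell^2\sigma^2),\qquad 1+x\cdot Y/h^2=P+O(\ell\Delta_0).
\end{gather*}
Completing the square in $\Delta_0^2$, we find
\begin{gather*}
\int_{-1}^1\frac{d\sigma}{\Delta_0^3}=\frac{2\sqrt P}{|d|^2+(p\wedge d)^2}+O(1),\\
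\int_{-1}^1\frac{\sigma^2d\sigma}{\Delta_0^3}=\frac2{P^{3/2}}\log\frac1{|d|}+O(1),\qquad
\int_{-1}^1\frac{d\sigma}{\Delta_0}=\frac2{\sqrt P}\log\frac1{|d|}+O(1).
\end{gather*}
Since $ix/h=p+O(|d|)$, we obtain
\begin{align*}
\mathsf k&=K_p(d)-\frac{iy}{2h^2}\log\frac1{|d|}+O\Big(\ell+\ell^3\log\frac1{|d|}\Big),\\
\mathsf g&=\Big(1+\frac{|x|^2}{2h^2}+O(\ell^4)\Big)\log\frac1{|d|}+O(1).
\end{align*}
Replacing $p$ by $i(x+y)/2h$ changes $K_p(d)$ by $O(\ell)$. Rescaling with $\ell^2=1/L$ gives the result.
\end{proof}

\section{}\label{appB}

\begin{proof}[Proof of Lemma \ref{DG}]
Constants depend only on $C_0$. Put
\[
\Psi=\Phi-\frac{t-t'}{\bar t},\qquad a_k=2-2^{-k},\qquad m_k=\frac{\bar t}{\varrho^2}\,\sup_t\int_{\{\Psi>a_k\}}\mu\qquad(k\ge0).
\]
We prove by induction that $m_k\le4^{1-k}\eta$. For $k=0,1$ this follows from (ii). Assume it up to some $k\ge1$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,a_k]$ and to $1$ on $[a_{k+1},\infty)$, with $|\chi'|\le C2^k$ and $|\chi''|\le C4^k$. Put $\varphi=\chi(\Psi)$. By (i), $\int\varphi\mu=0$ at time $t'$. By (iii),
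\begin{equation}\label{dg1}
\frac d{dt}\int\varphi\mu\le\int\chi'(\Psi)\Big[\frac{\eta-1}{\bar t}+\nabla\Phi(x)\cdot\int_{\{\Phi>0\}}\mathcal B(x,y)\mu(y)\,dy\Big]\mu(x)\,dx .
\end{equation}
We divide $\{\Phi>0\}$ into the set $\mathcal N=\{\Psi>a_{k-1}\}$, the shells $\{a_l<\Psi\le a_{l+1}\}$ with $0\le l\le k-2$, and the part where $\Psi\le1$.

If $\chi'(\Psi(x))\neq0$, then $\Psi(x)>a_k$. So $x$ is at distance at least $2^{-l-2}\varrho/C_0$ from the $l$-th shell, and at least $\varrho/2C_0$ from $\{\Psi\le1\}$. Together these sets contribute to the bracket in \eqref{dg1} at most
\[
\frac C{\bar t}\Big(\eta+\sum_{l\le k-2}2^lm_l\Big)\le\frac{C\eta}{\bar t}\le\frac{1-\eta}{\bar t},
\]
if $\eta$ is small. Only the contribution of $\mathcal N$ is left. Since $\nabla\varphi$ vanishes outside $\mathcal N$ and $\mathcal B$ is antisymmetric,
\[
\frac d{dt}\int\varphi\mu\le\frac12\iint_{\mathcal N\times\mathcal N}\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot\mathcal B(x,y)\,\mu(x)\mu(y)\le\frac{C4^k}{\varrho^2}\Big(\frac{\varrho^2m_{k-1}}{\bar t}\Big)^2 .
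\]
Integrating in time gives $m_{k+1}\le C4^km_{k-1}^2\le256\,C\eta\cdot4^{-k}\eta$. This closes the induction if $\eta$ is small.

Letting $k\to\infty$, we see that the open set $\{\Psi>2\}$ carries no mass. Hence $\Phi\le3$ on the support of $\mu$.
\end{proof}

\end{document}
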